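\documentclass[11pt]{amsart}
\usepackage{amssymb, amsmath, amsthm, mathrsfs}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{assumption}[theorem]{Assumption}
\numberwithin{equation}{section}

\renewcommand{\P}{\mathrm{P}}
\newcommand{\E}{\mathrm{E}}
\newcommand{\Var}{\mathrm{Var}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Bigeodesics in Dynamical Last Passage Percolation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Exponential last passage percolation on $\Z^2$ has no non-trivial bi-infinite geodesics. We prove that none appears at an exceptional time when the weights are resampled in continuous time. This answers a question of Bhatia. We also show that a non-axial geodesic of length $N$ visits the origin during a unit time interval with probability at most $C/\log N$, which is the order of his lower bound. The proof adapts the selection of good scales used to rule out multiple points of Gaussian random fields in critical dimensions. It also covers stirring and the Kipnis--Marchioro--Presutti dynamics.
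\end{abstract}

\maketitle

\section{Introduction}

Let $\omega=\{\omega_v, v\in\Z^2\}$ be independent exponential random variables with mean one. Paths have steps $(1,0)$ and $(0,1)$. For $v\le v'$ coordinatewise, let $T(v,v')$ be the largest sum of weights along a path from $v$ to $v'$, endpoints included. A path is a \emph{geodesic} if each of its finite subpaths attains this maximum, and a bi-infinite geodesic is a \emph{bigeodesic}. Horizontal and vertical lines are bigeodesics, and are called trivial. Now let the weights evolve as a stationary process $\{\omega^t,t\ge0\}$, for instance by resampling each of them at rate one. We call a time $t$ \emph{exceptional} if $\omega^t$ has a non-trivial bigeodesic.

The existence of bigeodesics in planar random metrics is an old question, attributed to Furstenberg in \cite{Kesten}. For the static model above, it was answered in the negative by Basu, Hoffman and Sly \cite{BHS} and by Bal\'azs, Busani and Sepp\"al\"ainen \cite{BBS}. An event of probability zero can still occur at random times, as infinite clusters do in critical dynamical percolation \cite{SS}. Bhatia \cite{B1} asked whether this happens for bigeodesics. He showed that, with probability at least $c/\log N$, the origin is the midpoint of a non-axial geodesic of length $N$ at some time in $[0,1]$. He conjectured that the exceptional times, if any, form a set of Hausdorff dimension zero. For the Brownian version of the model he proved that the dimension is at most $1/2$ \cite{B2}, and recently that it is zero \cite{B3}. To our knowledge, existence has remained undecided in both models.

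The problem is critical. At a fixed time, the origin lies on a non-axial geodesic of length $N$ with probability of order $N^{-1/3}$. Such geodesics are expected to decorrelate in a time of order $N^{-1/3}$; see \cite{GH} for the Brownian model. A first moment computation at one scale therefore gives at best a bounded quantity. Our purpose is to show that there are no exceptional times in the exponential model, and that $1/\log N$ is also an upper bound. We do not treat the Brownian model.

The same obstacle arises for multiple points of Gaussian random fields in critical dimensions. It was overcome by Talagrand \cite{T98} and by Dalang, Lee, Mueller and Xiao \cite{DLMX}, and we use their main idea. One considers a long block of scales and lets the useful scales depend on the point under study. By independence between scales, a shortage of good scales is so unlikely that a crude count disposes of it. Our version of this statement is Proposition \ref{prop:good}. We then combine the good scales by averaging test functions rather than by building a cover. This is the logarithmic cut-off of potential theory; see \cite{Lyons} for an early use of capacities in a critical dynamical problem. The energy of the test functions is controlled by Proposition \ref{prop:merge}, a coalescence estimate that holds on the rare event that the origin is close to being on a geodesic. The comparison of a geodesic with two random walks is taken from \cite{BBS}, and the queueing identities from \cite{FS}. Coalescence estimates without the rare event can be found in \cite{SSh}.

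Section 2 contains the assumptions and the main result, Theorem \ref{main}. Section 3 collects the estimates, and Section 4 gives the proof. In Section 5 we verify the assumptions for three dynamics.

The letters $c$ and $C$ denote positive constants whose values may change. Constants that stay fixed are written $K_0,K_1$. A \emph{dyadic} integer is a power of $2$, and $o=(0,0)$.

\section{Assumptions and the main result}

If $g$ is a function of the weights, $\Var_v\, g$ denotes its variance with respect to $\omega_v$, the other weights being fixed.

\begin{assumption}\label{a1}
For each $t\ge0$, $\omega^t$ has the law of $\omega$. For each $v$, the function $t\mapsto\omega^t_v$ is right-continuous and piecewise constant.
\end{assumption}

\begin{assumption}\label{a2}
There is a constant $K_0$ such that, for every $s\ge0$ and every bounded Borel function $g$ of finitely many weights,
\[
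\E\sup_{s\le t\le s+1}g(\omega^t)^2\le K_0\Big(\E\, g(\omega)^2+\sum_v\E\,\Var_v\, g(\omega)\Big).
\]
\end{assumption}

Assumption \ref{a2} is a consequence of reversibility when the weights are updated locally at a bounded rate; see Lemma \ref{lem:rev}. Both assumptions are preserved by time shifts and by the symmetries of $\Z^2$.

\begin{theorem}\label{main}
Suppose that Assumptions \ref{a1} and \ref{a2} hold. Then, almost surely, there is no $t\ge0$ for which $\omega^t$ has a non-trivial bigeodesic.
\end{theorem}

The main step is the following bound. For the resampling dynamics, it has the same order as the lower bound in \cite{B1}.

\begin{theorem}\label{rate}
Suppose that Assumptions \ref{a1} and \ref{a2} hold. Let $\kappa\in(0,1)$ and $Q_N=\Z^2\cap[\kappa N,N]^2$. There is a constant $C$ such that, for all $N\ge2$,
\[
\P\big(\exists\,t\in[0,1]:\ \text{some geodesic of $\omega^t$ from $-Q_N$ to $Q_N$ visits }o\big)\le \frac{C}{\log N}.
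\]
\end{theorem}

\section{Preliminaries}

We use auxiliary random variables that do not depend on $t$ and are independent of the dynamics. We call them \emph{frozen}. A function or an event is \emph{local} if it is determined by frozen variables and by the weights in a box $[-L,L]^2$. Gradients are taken with respect to these weights. Statements in which $t$ does not appear concern a fixed time.

\begin{lemma}\label{lem:dyn}
{\rm(a)} An event $F$ that is local in $[-L,L]^2$ occurs at some time in $[0,1]$ with probability at most $CL^2\,\P(F)$.

{\rm(b)} Let $p>1$ and $0<\theta<1$. Let $g_i$, indexed by finitely many integers $i\ge1$, be local functions with values in $[0,1]$ that are Lipschitz in the weights. Suppose that, for some $K$ and some $\sigma_i\ge1$,
\[
\P(g_i>0)\le K\theta^i,\qquad \big\||\nabla g_i|^2\big\|_{L^p}\le K\sigma_i\,\theta^{-i(1-1/p)}.
\]
Put $G=\sum_i g_i/\sigma_i$ and $\Sigma=\sum_i1/\sigma_i$. Then $\P(\sup_{t\le1}G(\omega^t)\ge\Sigma/2)\le C/\Sigma$, where $C$ depends only on $K_0,K,p,\theta$.
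\end{lemma}

\begin{proof}
We apply Assumption \ref{a2} conditionally on the frozen variables. Taking $g=\1_F$ gives (a). For (b), note that $\nabla g_l=0$ almost everywhere on $\{g_l=0\}$. For $l\ge i$, H\"older's inequality gives $\E[|\nabla g_i|^2;g_l>0]\le C\sigma_i\theta^{(l-i)(1-1/p)}$. Hence
\[
\E\big[|\nabla g_i|\,|\nabla g_l|\big]\le C(\sigma_i\sigma_l)^{1/2}\,\theta^{(l-i)(1-1/p)/2},
\]
and so $\E|\nabla G|^2\le C\Sigma$. Also $\E G^2\le K(\sum_i\theta^{i/2}/\sigma_i)^2\le C\Sigma$. The exponential law satisfies the Poincar\'e inequality $\Var f\le4\E(f')^2$ \cite{BL}. Thus $\E\sup_{t\le1}G(\omega^t)^2\le C\Sigma$, and Markov's inequality concludes the proof.
\end{proof}

In particular, a local event of probability zero never occurs. Geodesics between given vertices are therefore unique at all times.

We next recall the queueing maps. Let $A,B$ be positive sequences indexed by $\Z$, with $\sum_{y<i\le0}(B_i-A_i)\to-\infty$ as $y\to-\infty$. Define sequences $J=J(A,B)$, $D=D(A,B)$ and $R=R(A,B)$ by
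\[
J_x=\max_{y\le x}\Big\{B_y+\sum_{y<i\le x}(B_i-A_i)\Big\},\qquad D_x=B_x+(A_x-J_{x-1})^+,\qquad R_x=A_x\wedge J_{x-1}.
\]
Then $J_x=B_x+(J_{x-1}-A_x)^+$, $J_x-D_x=J_{x-1}-A_x$ and $J_{x-1}=R_x+(J_x-D_x)^+$. If $D_x>B_x$, then $A_x>J_{x-1}$ and $D_x>J_x$, and therefore
\begin{equation}\label{idle}
A_x>J_y+\sum_{y<i<x}(B_i-A_i)\quad(y<x),\qquad D_x>J_y+\sum_{x<i\le y}(R_i-D_i)\quad(y\ge x).
\end{equation}
An \emph{exponential sequence} is an i.i.d.\ sequence of exponential variables. For a \emph{slope} $\xi>0$, put $\mu(\xi)=1+\xi^{-1/2}$. The following facts are proved by Fan and Sepp\"al\"ainen \cite[Sections 3--5 and Appendix B]{FS}. The first is Burke's theorem.

\begin{lemma}\label{lem:FS}
{\rm(i)} Let $A,B$ be independent exponential sequences with rates $\alpha<\beta$. For each $x$, the variables $D_i,R_i$ $(i\le x)$ and $J_x$ are mutually independent and exponential, with rates $\alpha$, $\beta$ and $\beta-\alpha$ respectively.

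{\rm(ii)} Whenever both sides are defined, $D(D(I^3,I^2),I^1)=D\big(D(I^3,R(I^2,I^1)),D(I^2,I^1)\big)$.

{\rm(iii)} There is a family $b=\{b^\xi,\xi>0\}$ of random sequences such that, for $\xi_1>\xi_2>\xi_3$,
\[
(b^{\xi_1},b^{\xi_2},b^{\xi_3})\overset{d}{=}\big(I^1,\ D(I^2,I^1),\ D(D(I^3,I^2),I^1)\big),
\]
where the $I^l$ are independent exponential sequences with means $\mu(\xi_l)$. If $B$ is an independent exponential sequence with mean one, then $\{D(b^\xi,B)\}$ and $\{b^\xi\}$ have the same finite-dimensional distributions.
\end{lemma}

Thus, for $\xi_1>\xi_2$, we have $b^{\xi_1}\le b^{\xi_2}$, and $\{b^{\xi_1}_i\}_{i>0}$ is independent of $\{b^{\xi_2}_i\}_{i\le0}$.

Given $L$, replace the weights outside $[-L,L]^2$ by frozen independent exponential weights. This changes neither the law of the environment at a fixed time nor the geodesics with endpoints in the box. It makes all the objects below local. We specify $L$ whenever Lemma \ref{lem:dyn} is applied.

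Let $b_n$, $n\ge1$, be independent frozen copies of $b$. Define $h_n^\xi$ on row $-n$ by $h_n^\xi(0,-n)=0$ and $h_n^\xi(x,-n)-h_n^\xi(x-1,-n)=b^\xi_{n,x}$. For $v=(x,y)$ with $-n<y\le0$, set
\[
h_n^\xi(v)=\max_{x'\le x}\big\{h_n^\xi(x',-n)+T((x',1-n),v)\big\}.
\]
Since $\mu(\xi)>1$, the maximum is a.s.\ attained, by a unique path $\pi_n^\xi(v)$ from row $-n$ to $v$. We write
\[
\pi_n^\xi(x)=\pi_n^\xi((x,0)),\qquad H_n^\xi(x)=h_n^\xi(x,0)-h_n^\xi(o).
\]
Passing to the next row applies $D(\cdot,B)$ to the increments, where $B$ lists the weights of that row. Hence, on every row, the increments of $\{h_n^\xi\}_\xi$ have the law of $b$ and are independent of the weights in higher rows.

A hat denotes the same construction, with independent copies $\hat b_n$, after the reflection $(x,y)\mapsto(-x,1-y)$. Objects with hats are independent of those without. The reflection preserves the edge $\mathbf e$ from $o$ to $(0,1)$. If a path contains $\mathbf e$, we write $\gamma$ for its part ending at $o$, and $\hat\gamma$ for the reflection of the rest.

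For a path $\pi$ ending in row $0$, let
\[
X_\pi(k)=\sup\{-x:(x,y)\in\pi,\ y>-k\}.
\]
We use two planarity facts. In both, $\pi$ comes from row $-k$ or below, and $X_{\pi'}(k)\ge X_\pi(k)$.
\begin{enumerate}
\item[(P1)] If $\pi'$ ends to the right of $\pi$, then $\pi$ and $\pi'$ share a vertex above row $-k$.
\item[(P2)] If both paths end at $o$ and are geodesics above row $-k$, then $X_{\pi'}(k')\ge X_\pi(k')$ for all $k'\le k$. Otherwise uniqueness of geodesics would fail.
\end{enumerate}
If $z\in\pi_n^\xi(v)$ lies above row $-n$ and $z\le v'$, the definition of $h_n^\xi$ gives
\begin{equation}\label{cross}
h_n^\xi(v)-h_n^\xi(v')\le T(z,v)-T(z,v'),\quad\text{with strict inequality unless }z\in\pi_n^\xi(v').
\end{equation}
Consider a geodesic containing $\mathbf e$. Suppose that, above row $-n$, $\pi_n^\xi(x)$ meets $\gamma$ and $\hat\pi_n^{\xi'}(-x)$ meets $\hat\gamma$. Between the two meeting points, the geodesic is at least as heavy as any path through the edge from $(x,0)$ to $(x,1)$. So \eqref{cross} yields
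\begin{equation}\label{route}
H_n^\xi(x)+\hat H_n^{\xi'}(-x)\le0.
\end{equation}

The next bound is due to Emrah, Janjigian and Sepp\"al\"ainen \cite{EJS}. We repeat their argument because we need uniformity as $\xi\to\infty$.

\begin{lemma}\label{lem:exit}
Let $\xi_0>0$. For all $\xi\ge\xi_0$, $1\le k\le n$ and $0<\delta\le1$, the path $\pi=\pi_n^\xi(0)$ satisfies
\[
\P\big(|X_\pi(k)-\xi k|\ge\delta\xi k\big)\le Ce^{-c\delta^3k},
\]
where $c$ and $C$ depend only on $\xi_0$.
\end{lemma}

\begin{proof}
Put $\rho=1/\mu(\xi)$ and fix an integer $M\ge1$. Apply Lemma \ref{lem:FS}(i) row by row. The increments of $h_n^\xi$ along the bottom and left sides of $[-M,0]\times[-k,0]$, and the weights at the other vertices of this rectangle, are independent exponentials with rates $\rho$, $1-\rho$ and $1$. Regard the increments as boundary weights. Then $X_\pi(k)<M$ exactly when the heaviest path across the rectangle starts along the bottom side.

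Rescale the boundary weights to have rates $\alpha$ and $1-\beta$, where $\alpha,\beta\in(0,1)$, and let $G(\alpha,\beta)$ be the resulting passage time. The identity of Rains, in the form given in \cite{EJS}, states that
\[
\E\, e^{(\alpha-\beta)G(\alpha,\beta)}=\exp\int_\beta^\alpha\Gamma(s)\,ds,\qquad\Gamma(s)=\frac Ms+\frac k{1-s}.
\]
Let $\zeta$ minimize $\Gamma$, so that $\zeta=1/\mu(M/k)$, and let $\sigma=(\rho+\zeta)/2$. If $\zeta<\rho$ and $X_\pi(k)<M$, then $G(\sigma,\zeta)=G(\sigma,\rho)$, since the changes of rates favor the bottom side. Likewise, if $\zeta>\rho$ and $X_\pi(k)\ge M$, then $G(\zeta,\sigma)=G(\rho,\sigma)$.

In each case, multiply the difference of the two passage times by $|\rho-\zeta|/4$, exponentiate, and use the Cauchy--Schwarz inequality. Since $\Gamma'(\zeta)=0$ and $\Gamma''(s)\ge2k(1-s)^{-3}$, the event in question has probability at most
\[
\exp\Big(-\frac12\Big|\int_\rho^\sigma\Gamma-\int_\sigma^\zeta\Gamma\Big|\Big)\le\exp\Big(-\frac{k\,|\zeta-\rho|^3}{16\,(1-\zeta\wedge\rho)^3}\Big).
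\]
If $\delta\xi k\ge4$, choose $M$ on either side of $\xi k$ with $|M/(\xi k)-1|\in[\delta/4,\delta/2]$. Then $|\zeta-\rho|\ge c\delta(1-\zeta\wedge\rho)$, and the claim follows. If $\delta\xi k<4$, it is trivial.
\end{proof}

The same bound holds for the displacement of $\pi_n^\xi(v)$ over its top $k$ rows, for any $v$. From now on, $\cI$ is a compact subinterval of $(0,\infty)$ on which constants may depend. Estimates stated for slopes in $\cI$ will also be used in a small neighborhood of $\cI$. Part (a) of the next lemma is a straightness estimate in the spirit of Newman \cite{Newman}.

\begin{lemma}\label{lem:geo}
{\rm(a)} Let $\xi\ge\xi_0$ and $m\ge1$. Outside an event of probability $C\xi^2m^3e^{-cm}$, the following holds for all $t\in[0,1]$. If a geodesic $\gamma$ ends at $o$ and $X_\gamma(k)\ge\xi k$ for some $k\ge m$, then $X_\gamma(m)\ge\xi m/2$. The constants depend on $\xi_0$ but not on $\xi$.

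{\rm(b)} Let $\xi\in\cI$ and $0<\delta\le\xi/4$. Outside an event of probability $Cn^2e^{-c\delta^3n}$, at no time in $[0,1]$ is there a geodesic containing $\mathbf e$ such that $\hat\gamma$ reaches row $-n$, $X_\gamma(n)\ge\xi n$ and $X_{\hat\gamma}(n)\le(\xi-3\delta)n$.

Both statements hold with $\gamma$ and $\hat\gamma$ exchanged.
\end{lemma}

\begin{proof}
(a) For $s\ge0$, put $m_s=2^sm$ and $\zeta_s=\xi(1-2^{-1-s/4})$. For $m_s<k\le m_{s+1}$, let $\pi=\pi_k^{(\zeta_s+\zeta_{s+1})/2}(0)$, with $L$ a large multiple of $\xi m_s$. By Lemmas \ref{lem:exit} and \ref{lem:dyn}(a), we have $X_\pi(k)\le\zeta_{s+1}k$ and $X_\pi(m_s)\ge\zeta_sm_s$ at all times, except with probability $C\xi^2m_s^2\exp(-c2^{s/4}m)$. Then $\pi$ lies in the box, and by (P2), $X_\gamma(k)\ge\zeta_{s+1}k$ implies $X_\gamma(m_s)\ge\zeta_sm_s$. Sum the probabilities over $k$ and $s$, and iterate down to $s=0$.

(b) We may assume that $x=\lfloor\delta n/2\rfloor\ge1$. Let $\pi=\pi_n^{\xi-\delta}(-x)$ and $\hat\pi=\hat\pi_n^{\xi-2\delta}(x)$. By Lemma \ref{lem:exit} and Chernoff's bound, except with probability $Ce^{-c\delta^3n}$,
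\[
X_\pi(n)\le\xi n,\qquad X_{\hat\pi}(n)\ge(\xi-3\delta)n,\qquad H_n^{\xi-\delta}(-x)+\hat H_n^{\xi-2\delta}(x)>0.
\]
Indeed, the last sum has mean at least $c\delta x$. Lemma \ref{lem:dyn}(a), with $L=Cn$, extends these inequalities to all times. A geodesic as in (b) would meet $\pi$ and $\hat\pi$ inside the box, by (P1). This contradicts \eqref{route}.
\end{proof}

For dyadic $2\le m\le n$, let $\cR(n,m,\xi,\delta)$ be the event that
\[
|X_\pi(k)-\xi k|\le\delta m\quad\text{for }k\in\{m/2,m\}\text{ and all }\pi=\pi_n^\xi(x)\text{ with }|x|\le\delta m/2.
\]
The next lemma attributes a failure of this event to a range of rows.

\begin{lemma}\label{lem:loc}
Let $\xi\in\cI$ and $m^{-1/3}\le\delta\le m^{-1/10}$. Up to a null set, $\cR(n,m,\xi,\delta)^c$ is covered by events $F_u$, indexed by dyadic $u\le m$, with the following properties. The event $F_u$ depends only on $b_n$ and on the rows $y$ with $-n<y\le-\lfloor u/2\rfloor$, and
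\[
\P(F_u)\le C\,(u/2m)^{c\delta^3m}.
\]
\end{lemma}

\begin{proof}
We may assume that $m$ is large. Put $d_u=\frac12\delta m(1+\sqrt{u/m})$, and let $u_0$ be the dyadic integer in $[\delta^2m,2\delta^2m)$. For $u_0<u\le m$, consider the two extreme vertices $v$ of row $-u/2$ whose columns are within $d_{u/2}$ of $-\xi u/2$. Let $F_u$ be the event that one of the two paths $\pi_n^\xi(v)$ leaves row $-u$ at a distance greater than $d_u$ from column $-\xi u$. Since $d_u-d_{u/2}\ge\delta\sqrt{um}/8$, Lemma \ref{lem:exit} gives
\[
\P(F_u)\le C\exp\big(-c\delta^3m\sqrt{m/u}\big).
\]
Let $F_1$ be the event that $|X_\pi(u_0)-\xi u_0|>d_{u_0}$ for one of the paths $\pi=\pi_n^\xi(\pm\lfloor\delta m/2\rfloor)$. Its probability is at most $Ce^{-c\delta^2m}$, which suffices because $\delta\log(2m)\le C$. Let the other $F_u$ be empty.

The paths $\pi_n^\xi(v)$ do not cross each other. If no $F_u$ occurs, induction on $u$ therefore gives $|X_\pi(u)-\xi u|\le d_u\le\delta m$ for $u_0\le u\le m$ and all the paths $\pi$ in the definition of $\cR(n,m,\xi,\delta)$.
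\end{proof}

We now select the good scales. Let $N$ be dyadic, and let $\mathscr S_N$ be the set of powers of $8$ in $[N^{1/4},N^{1/2}]$. For a constant $K_1\ge30$, put
\[
\delta_n=K_1n^{-1/3},\qquad\Delta_{n,m}=\delta_n(n/m)^{1/6}.
\]
Given $\xi\in\cI$, let $\xi_n$ be a nearest point of $\delta_n\Z$. We say that $n\in\mathscr S_N$ is \emph{good} for $\xi$ if all the events
\begin{equation}\label{good}
\cR(n,n,\xi_n\pm3\delta_n,\delta_n),\qquad\cR\big(m,m,\xi\pm\tfrac{31}{30}\Delta_{n,m},\tfrac1{30}\Delta_{n,m}\big)\quad(n<m\le N,\ m\text{ dyadic})
\end{equation}
occur. The following proposition plays the role of the main estimate of \cite{DLMX} and of \cite[Proposition 3.4]{T98}.

\begin{proposition}\label{prop:good}
One can choose $K_1$ so that, for all large dyadic $N$ and all $\xi\in\cI$,
\[
\P\big(\text{at least three quarters of the scales in $\mathscr S_N$ are good for }\xi\big)\ge1-N^{-4}.
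\]
\end{proposition}

\begin{proof}
Let layer $s\ge0$ consist of $b_{2^s}$ and the rows $y$ with $-2^s<y\le-\lfloor2^{s-1}\rfloor$. The layers are independent. If $n$ is not good, then an event in \eqref{good} fails at some depth $m\ge n$, and one of the corresponding events $F_u$ of Lemma \ref{lem:loc} occurs. Attach $F_u$ to the interval $\cJ$ of integers from $\log_2(u\wedge n)$ to $\log_2m$. This interval contains $\log_2n$, the event depends only on the layers in $\cJ$, and
\[
\P(F_u)\le C(u/2m)^{cK_1^3\sqrt{m/n}}\le Ce^{-cK_1^3|\cJ|}.
\]
At most $2|\cJ|^2$ events are attached to a given interval. For any prescribed $\lambda$, their union $F(\cJ)$ thus has probability at most $e^{-\lambda|\cJ|}$, once $K_1$ is large.

Suppose that more than a quarter of the scales are not good. Then the intervals $\cJ$ for which $F(\cJ)$ occurs cover more than $|\mathscr S_N|/4$ integers. Some disjoint subfamily of them has total size at least $|\mathscr S_N|/8$. There are at most $3^{1+\log_2N}$ families of disjoint intervals in $[0,\log_2N]$. By independence, the probability is at most $3^{1+\log_2N}e^{-\lambda|\mathscr S_N|/8}$. Since $|\mathscr S_N|\ge c\log N$, it remains to take $\lambda$ large.
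\end{proof}

We fix this value of $K_1$ and allow constants to depend on it. We need two estimates for random walks started at $0$. Put
\[
a_w(x)=x^{1/2}(x/w)^{1/100}.
\]
This function is concave in $x$ and decreasing in $w$. In the next two lemmas, all exponential variables have means in $[1,K]$, and constants depend only on $K$. The first proof follows an argument of \cite{DSW}.

\begin{lemma}\label{lem:rw1}
Let the steps of $S$ be differences of two independent exponential variables whose means differ by at most $Kw^{-1/2}$. For $s\ge0$ and $1\le\ell\le w$,
\[
\P\big(S(x)\le s+a_w(x)\text{ for }1\le x\le\ell\big)\le C(1+s)\,\ell^{-1/2}.
\]
\end{lemma}

\begin{proof}
Let $\nu$ be the mean step, $\bar S(x)=S(x)-\nu x$ and $f(x)=s+a_w(x)+|\nu|x$. Let $\tau$ be the first $x$ with $\bar S(x)>f(x)$, and put $P_x=\P(\tau>x)$. It suffices to bound $P_\ell$. By lack of memory, the overshoot at time $\tau$ is exponential. Optional stopping gives
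\[
\E\big[f(\ell)-\bar S(\ell);\tau>\ell\big]\le K+s+\sum_{0\le x<\ell}\big(f(x+1)-f(x)\big)P_x.
\]
Both $(f(\ell)-\bar S(\ell))^+$ and $\1_{\{\tau>\ell\}}$ are decreasing functions of the steps. By Harris' inequality, the left side is at least $c\sqrt\ell\,P_\ell$. Since $\sum_{1\le x<w}(f(x+1)-f(x))x^{-1/2}\le C$, Gronwall's lemma applied to $\sqrt x\,P_x$ finishes the proof.
\end{proof}

\begin{lemma}\label{lem:rw2}
Let $Z^1,Z^2,Z^3$ be independent random walks with exponential steps whose means differ by at most $K\ell^{-1/2}$. For $s\ge1$,
\[
\P\big(Z^i(x)\le Z^{i+1}(x)+s+a_\ell(x)\text{ for }i=1,2\text{ and }1\le x\le\ell\big)\le C(s/\sqrt\ell)^{11/4}.
\]
\end{lemma}

\begin{proof}
We may assume that $s\le\sqrt\ell$. Put $s'=s+\ell^{1/100}$, and let $\mu_i$ be the mean step of $Z^i$. By \cite{KMT}, there are independent standard Brownian motions $W^i$ such that, except with probability $C\ell^{-2}$,
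\[
|Z^i(\lfloor x\rfloor)-\mu_ix-\mu_iW^i(x)|\le Cs',\qquad|W^i(x)|\le s'\sqrt\ell\qquad(0\le x\le\ell).
\]
Since $x\ell^{-1/2}\le a_\ell(x)$, the event in the lemma then implies $W^i\le W^{i+1}+Cs'+Ca_\ell$ on $[0,\ell]$, for $i=1,2$. Without the term $Ca_\ell$, this says that three Brownian motions do not collide, which has probability at most $C(s'/\sqrt\ell)^3$ \cite{Grabiner}. As $\int_0^\ell(a_\ell')^2\le C$, the Cameron--Martin formula and H\"older's inequality remove that term at the price of raising the bound to the power $20/21$. Finally, $s'/\sqrt\ell\le2(s/\sqrt\ell)^{49/50}$.
\end{proof}

Let $n$ be a large power of $8$ and let $\xi\in\cI$. Put $w=n^{2/3}$ and $\xi_\pm=\xi\pm3\delta_n$, and define
\begin{equation}\label{walks}
S^+(x)=H_n^{\xi_+}(x)+\hat H_n^{\xi_-}(-x),\qquad S^-(x)=H_n^{\xi_-}(-x)+\hat H_n^{\xi_+}(x)\qquad(x\ge0).
\end{equation}
By the remark after Lemma \ref{lem:FS}, these are independent random walks. Let $\cA$ be the event that $S^\pm(x)\le a_w(x)$ for both signs and all $1\le x\le w$. Lemma \ref{lem:rw1} gives
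\begin{equation}\label{PA}
\P(\cA)\le C/w.
\end{equation}
Let $\tau_j^\pm$ be the least dyadic $k$ such that either $k=n$, or $\pi_n^{\xi_\pm}(0)$ and $\pi_n^{\xi_\pm}(\pm j)$ meet above row $-k$. The important feature of the next estimate is that the exponent of $j/w$ exceeds $1$.

\begin{proposition}\label{prop:merge}
For all dyadic $j\le w$ and $k<n$, and for both signs,
\[
\P\big(\cA\cap\{\tau_j^\pm>k\}\big)\le\frac Cw\cdot\frac nk\Big(\frac jw\Big)^{26/25}.
\]
\end{proposition}

\begin{proof}
Put $\lambda=j/w$. By \eqref{PA}, we may assume that $k\ge n\lambda^{26/25}$ and that $\lambda$ is smaller than a suitable constant. Let $r=\lambda^{-1/200}$, which is then large, and let $\eps=rk^{-1/3}$. We have
\begin{equation}\label{param}
k\ge n^{3/10},\qquad r\le n^{1/300},\qquad\eps\ge6\delta_n,\qquad j\eps^2=r^2\lambda(n/k)^{2/3}\le r^2\lambda^{1/4}\le1.
\end{equation}
Let $\zeta_2=\xi_\pm$, according to the sign considered, and let $\zeta_1=\zeta_2+2\eps$ and $\zeta_3=\zeta_2-2\eps$. Put $\cR=\bigcap_{l=1}^3\cR(n,k,\zeta_l,\eps)$.

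\emph{Step 1: the event $\cA\cap\cR^c$.}
For dyadic $m$ with $k^{3/4}\le m<k$, put $\eps_m=rk^{1/6}m^{-1/2}$. Then $\eps\le\eps_m\le m^{-1/10}$ and $\eps_m^3m=r^3\sqrt{k/m}$. Let $G_m$ be the intersection of the four events $\cR(n,m,\xi_\pm,\eps_m)$ and $\cR(m,m,\xi\pm3\eps_m,\eps_m)$. On $G_m$, (P1) shows that $\pi_m^{\xi\pm3\eps_m}(\pm x)$ meets $\pi_n^{\xi_\pm}(0)$ for $1\le x\le\eps_m^{-2}$. Two applications of \eqref{cross} give
\[
H_m^{\xi\pm3\eps_m}(\pm x)\le H_n^{\xi_\pm}(\pm x).
\]
Substitute the left sides into \eqref{walks}, and let $\cA_m$ be the event that the two resulting walks stay below $a_w$ for $1\le x\le\eps_m^{-2}$. Then $\cA\cap G_m\subset\cA_m$. The new walks are independent, so Lemma \ref{lem:rw1} gives $\P(\cA_m)\le C\eps_m^2$. The event $\cA_m$ depends only on $b_m$, on the rows above $-m$, and on $\hat b_n$.

Apply Lemma \ref{lem:loc} to each of the events defining $\cR$ and the $G_m$. Let $F_u^*$ be the union of all the resulting events of index $u$. It depends only on $b_n$, on the $b_m$ with $m\ge u$, and on the rows $y\le-\lfloor u/2\rfloor$. Since $r$ is large,
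\[
\P(F_u^*)\le C\sum_{u\le m\le k,\ m\text{ dyadic}}(u/2m)^{cr^3\sqrt{k/m}}\le C(u/2k)^{cr^3}.
\]
On $\cR^c$, let $u$ be the least index for which $F_u^*$ occurs. If $u\ge2k^{3/4}$, then $G_{u/2}$ holds by minimality, so $\cA$ implies $\cA_{u/2}$. The latter event is independent of $F_u^*$. Therefore
\begin{equation}\label{step1}
\P(\cA\cap\cR^c)\le C\sum_{u\le k,\ u\text{ dyadic}}\Big(\frac u{2k}\Big)^{cr^3}\frac{r^2k^{1/3}}u+Ck^{-cr^3}\le Cr^22^{-cr^3}k^{-2/3}+Cn^{-10}\le\frac Cw\cdot\frac nk\,\lambda^2.
\end{equation}

\emph{Step 2: the three profiles differ near the origin.}
Let $(x_0,x_1)=(0,j)$ for the sign $+$ and $(x_0,x_1)=(-j,0)$ for the sign $-$. Put $\cJ=(x_0,x_1]\cap\Z$ and $\eta^l_i=H_n^{\zeta_l}(i)-H_n^{\zeta_l}(i-1)$. Suppose that $\cR$ holds and that $\tau_j^\pm>k$. Since $j\le\eps^{-2}\le\eps k/2$, (P1) shows that $\pi_n^{\zeta_1}(x_1)$ meets $\pi_n^{\zeta_2}(x_0)$ at a vertex $z$ above row $-k$. This vertex is not on $\pi_n^{\zeta_2}(x_1)$. By \eqref{cross},
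\[
\sum_{i\in\cJ}\eta^1_i\le T(z,(x_1,0))-T(z,(x_0,0))<\sum_{i\in\cJ}\eta^2_i.
\]
In the same way, $\pi_n^{\zeta_3}(x_0)$ meets $\pi_n^{\zeta_2}(x_1)$, and $\sum_{\cJ}\eta^2_i<\sum_{\cJ}\eta^3_i$. Hence
\begin{equation}\label{differ}
\eta^1_i<\eta^2_i\quad\text{and}\quad\eta^2_{i'}<\eta^3_{i'}\qquad\text{for some }i,i'\in\cJ.
\end{equation}

\emph{Step 3: reduction to independent events.}
Realize $(\eta^1,\eta^2,\eta^3)$ as in Lemma \ref{lem:FS}(iii), and put
\[
Y=\eta^2,\qquad U=R(I^2,I^1),\qquad V=D(I^3,U),\qquad J=J(I^2,I^1),\qquad J'=J(V,Y).
\]
By parts (i) and (ii) of that lemma, $U,Y,V$ are exponential sequences with means $\mu(\zeta_1),\mu(\zeta_2),\mu(\zeta_3)$. The sequence $Y$ is independent of $(U,V)$, and $\eta^3=D(V,Y)$. For each $x$, the sequence $V_{\le x}$ is a function of $(I^3,U)_{\le x}$, while $V_{>x}$ depends on these variables only through $J_x(I^3,U)$. So part (i) also gives
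\begin{equation}\label{indep}
V_{\le x}\text{ is independent of }(U,V)_{>x},\qquad(U,V)_{\le x}\text{ is independent of }U_{>x}.
\end{equation}
Write $S^+(x)=\sum_{0<i\le x}(Y_i-\hat Y_i)$ for the sign $+$, and $S^-(x)=\sum_{-x<i\le0}(\hat Y_i-Y_i)$ for the sign $-$. The variables $\hat Y_i$ are increments of the profile with a hat. Define
\[
\Xi=\sqrt j+\mu(\zeta_2)+\sum_{W\in\{U,V,Y,\hat Y\}}\ \max_{\cJ'}\Big|\sum_{i\in\cJ'}\big(W_i-\mu(\zeta_2)\big)\Big|,
\]
where $\cJ'$ runs over the subintervals of $\cJ$.

Apply \eqref{idle} to the queue $(I^2,I^1)$ at $i$ and to the queue $(V,Y)$ at $i'$. Also use the monotonicity of the increments in the slope, and $a_w(j+x)\le\sqrt j+a_w(x)$. For the sign $+$, we find that $\cA$ and \eqref{differ} together imply:
\begin{enumerate}
\item[(a)] $H_n^{\zeta_3}(-x)+\hat H_n^{\xi_+}(x)\le a_w(x)$ for $1\le x\le w$;
\item[(b)] $J'_0\le\Xi$;
\item[(c)] $S^+(x)\le a_w(x)$ for $1\le x\le j$;
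\item[(d)] $\sum(U_i-Y_i)\le\Xi$ and $\sum(Y_i-\hat Y_i)\le\Xi+a_w(x)$ for $1\le x\le w-j$, the sums being over $j<i\le j+x$.
\end{enumerate}
For the sign $-$, they imply:
\begin{enumerate}
\item[(a)] $H_n^{\zeta_1}(x)+\hat H_n^{\xi_-}(-x)\le a_w(x)$ for $1\le x\le w$;
\item[(b)] $J_0\le\Xi$;
\item[(c)] $S^-(x)\le a_w(x)$ for $1\le x\le j$;
\item[(d)] $\sum(Y_i-V_i)\le\Xi$ and $\sum(\hat Y_i-Y_i)\le\Xi+a_w(x)$ for $1\le x\le w-j$, the sums being over $-j-x<i\le-j$.
\end{enumerate}
In both cases the following four objects are independent: the walk in (a), the variable $J'_0$ or $J_0$ in (b), the entries of $U,V,Y,\hat Y$ indexed by $\cJ$, and the entries summed in (d). For the sign $+$, Burke's theorem shows that $\eta^3_{\le0}$ and $J'_0$ are independent functions of $(V,Y)_{\le0}$, and we apply \eqref{indep} at $0$ and $j$. For the sign $-$, it shows that $\eta^1_{>0}=I^1_{>0}$, $J_0$ and $(U,Y,I^3)_{\le0}$ are independent, and we apply \eqref{indep} at $-j$.

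\emph{Step 4: conclusion.}
Let $\ell=\lfloor\eps^{-2}\rfloor$. Both $j$ and $\ell$ are at most $w/4$. By Lemma \ref{lem:rw1}, with $\ell$ in place of $w$, event (a) has probability at most $C\eps$. The variable in (b) is exponential with rate at most $C\eps$. So, given $\Xi=s$, event (b) has probability at most $C\eps s$.

Next consider (d), given $\Xi=s$. Let $F$ be the event that (d) holds for $x\le\ell$, and let $S(\ell)$ be the value of the second sum in (d) at $x=\ell$. Apply Lemma \ref{lem:rw1} to that sum after time $\ell$, and then H\"older's inequality and Lemma \ref{lem:rw2}. The conditional probability of (d) is at most
\[
Cw^{-1/2}\,\E\big[s+\sqrt\ell+|S(\ell)|;F\big]\le Cw^{-1/2}\eps^{-1}(s\eps)^{5/2}.
\]
For $s\ge\sqrt\ell$ this inequality holds trivially.

Finally, with $q=7/2$, we claim that $\E[\Xi^q;\text{(c)}]\le Cj^{(q-1)/2}$. Event (c) has probability at most $Cj^{-1/2}$ and is independent of $(U,V)$. Also $j\eps\le\sqrt j$. Doob's inequality therefore handles all the terms of $\Xi$ except those of $Y$ and $\hat Y$. For these two, split $\cJ$ into dyadic blocks, moving away from the origin. The block $(2^{i-1},2^i]$ is independent of the constraints in (c) up to $2^{i-1}$. Its contribution to the $L^q$ norm on (c) is thus at most $C2^{i/2}2^{-i/(2q)}$. Summing over $i$ proves the claim.

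Multiplying these bounds and using \eqref{param}, we get
\[
\P\big(\cA\cap\cR\cap\{\tau_j^\pm>k\}\big)\le C\eps w^{-1/2}(j\eps^2)^{5/4}
=\frac Cw\cdot\frac nk\,r^{7/2}\lambda\big(\lambda(n/k)^{2/3}\big)^{1/4}\le\frac Cw\cdot\frac nk\,\lambda^{1+\frac1{16}-\frac7{400}}.
\]
The last exponent exceeds $26/25$. Together with \eqref{step1}, this proves the proposition.
\end{proof}

\section{Proof of Theorem \ref{main}}

We first build the test functions and prove Theorem \ref{rate}. Let $N$ be a large dyadic integer, let $L\le CN$ and let $n\in\mathscr S_N$. With $S^\pm$ as in \eqref{walks}, put
\[
\Phi=\max_{\pm}\ \max_{1\le x\le w}\frac{S^\pm(x)}{a_w(x)},\qquad g_{n,\xi}=1\wedge(1-\Phi)^+,\qquad g_n=\max_\xi g_{n,\xi}.
\]
The last maximum is over the $\xi\in\delta_n\Z$ within distance $\delta_n$ of $\cI$. There are at most $Cn^{1/3}$ of them.

\begin{lemma}\label{lem:energy}
The function $g_n$ is Lipschitz in the weights. With $p=101/100$,
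\[
\P(g_n>0)\le Cn^{-1/3},\qquad\big\||\nabla g_n|^2\big\|_{L^p}\le Cn^{(1-1/p)/3}.
\]
\end{lemma}

\begin{proof}
The first bound follows from \eqref{PA}. Given the frozen variables, $h_n^\xi(v)$ is a maximum of finitely many affine functions of the weights in the box. Its gradient is a.s.\ the indicator of the vertices of $\pi_n^\xi(v)$ that lie in the box and above row $-n$. Hence $|\nabla H_n^{\xi_\pm}(\pm x)|^2$ is at most the number of vertices above row $-n$ that lie on exactly one of $\pi_n^{\xi_\pm}(0)$ and $\pi_n^{\xi_\pm}(\pm x)$.

Let $\hat\tau_j^\pm$ be the analogue of $\tau_j^\pm$ after reflection. The reflection exchanges $S^+$ and $S^-$, so Proposition \ref{prop:merge} applies to $\hat\tau_j^\pm$ as well. Put $k_j=\max\{\tau_j^+,\tau_j^-,\hat\tau_j^+,\hat\tau_j^-,j,n^{1/4}\}$.

By Lemma \ref{lem:exit}, outside an event of probability $C\exp(-cn^{1/4})$, all the paths entering \eqref{walks} for $x\le w$ move at most $Ck$ columns in their top $k$ rows, for all $k\in[n^{1/4},n]$. On the excluded event we have $|\nabla g_{n,\xi}|^2\le CLw\le Cn^5$, so its contribution is negligible. Off that event, planarity gives $|\nabla S^\pm(x)|^2\le Ck_j$ for $x\le j$. Consequently, a.s.\ off that event,
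\[
|\nabla g_{n,\xi}|^2\le C\,\1_{\cA}\sum_{j\le w,\ j\text{ dyadic}}\frac{k_j}{a_w(j)^2}.
\]
Let $\lambda=j/w$. Then $a_w(j)^2=w\lambda^{51/50}$ and $\max\{j,n^{1/4}\}\le n\lambda^{26/25}$. Summing Proposition \ref{prop:merge} over dyadic $k$, and using $p>1$, we obtain $\E[k_j^p;\cA]\le Cw^{-1}n^p\lambda^{26/25}$. Therefore
\[
\Big\|\1_{\cA}\frac{k_j}{a_w(j)^2}\Big\|_{L^p}\le Cw^{-1/p}\,\frac nw\,\lambda^{\frac{26}{25p}-\frac{51}{50}}.
\]
The exponent of $\lambda$ is positive, so the sum over $j$ is bounded. Thus $\E|\nabla g_{n,\xi}|^{2p}\le Cn^{(p-2)/3}$. Since $|\nabla g_n|^{2p}\le\sum_\xi|\nabla g_{n,\xi}|^{2p}$ almost surely, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{rate}]
We may assume that $N$ is large. After exchanging the axes if necessary, it suffices to consider geodesics that contain $\mathbf e$. Let $N'$ be the dyadic integer in $(\kappa N/4,\kappa N/2]$. Both $\gamma$ and $\hat\gamma$ reach row $-N'$. By Lemma \ref{lem:geo}(a), with $\xi=\kappa/2$ and $m=N'$, we may assume that
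\[
X_\gamma(N')/N',\ X_{\hat\gamma}(N')/N'\in[\kappa/4,4/\kappa].
\]
Rename $N'$ as $N$. Let $\cI=[\kappa/8,8/\kappa]$, and take $L=CN$ so large that the box contains the geodesic.

Apply Lemma \ref{lem:geo}(b) with $\delta=N^{-3/10}$ to every $\xi$ in the grid $\cI\cap\delta\Z$. Outside an event of probability $C/N$, both ratios are then within $N^{-1/4}$ of one point $\xi$ of this grid. Next apply Proposition \ref{prop:good}, its reflected version and Lemma \ref{lem:dyn}(a). Outside another event of probability $C/N$, for every $t\in[0,1]$ and every $\xi$ in the grid, at least half of the scales in $\mathscr S_N$ are good for $\xi$ in both half-planes.

Fix a time at which the geodesic exists, and let $n$ be such a scale. We show that $g_n=1$ at this time. We first claim that
\begin{equation}\label{tube}
|X_\gamma(m)/m-\xi|\le\Delta_{n,m}\qquad\text{for all dyadic }m\in[n,N].
\end{equation}
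This holds for $m=N$, since $\Delta_{n,N}\ge N^{-1/4}$. Suppose that it holds for some $m>n$. By \eqref{good}, $X_\gamma(m)$ lies between the values of $X_\pi(m)$ for the two paths $\pi=\pi_m^{\xi\pm31\Delta_{n,m}/30}(0)$. By (P2), the same is true at depth $m/2$. There \eqref{good} bounds the left side of \eqref{tube} by $\frac{11}{10}\Delta_{n,m}\le\Delta_{n,m/2}$. This proves \eqref{tube}, and the same argument applies to $\hat\gamma$.

In particular, $X_\gamma(n)/n$ and $X_{\hat\gamma}(n)/n$ are within $2\delta_n$ of $\xi_n$. Since $w\le\delta_nn/2$, the first pair of events in \eqref{good} and (P1) show that $\pi_n^{\xi_n\pm3\delta_n}(\pm x)$ meets $\gamma$ for $1\le x\le w$. The same holds with hats. By \eqref{route}, the walks \eqref{walks} with slope $\xi_n$ are nonpositive on $[1,w]$. Hence $g_n=1$.

We have shown that, outside the excluded events, the existence of the geodesic forces
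\[
\sup_{t\le1}\sum_{n\in\mathscr S_N}g_n(\omega^t)\ge|\mathscr S_N|/2.
\]
By Lemma \ref{lem:energy}, we can apply Lemma \ref{lem:dyn}(b) with $n=8^i$, $\theta=1/2$ and $\sigma_i=1$. The last event has probability at most $C/|\mathscr S_N|\le C/\log N$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
A non-trivial bigeodesic has both a vertical and a horizontal edge. By countability, it suffices to exclude non-trivial bigeodesics that contain $\mathbf e$ at some time in $[0,1]$. For such a bigeodesic, put
\[
\chi=\limsup_{k\to\infty}X_\gamma(k)/k,\qquad\hat\chi=\limsup_{k\to\infty}X_{\hat\gamma}(k)/k.
\]
If one of these numbers is $0$, exchange the axes and translate a vertical edge of the new path to $\mathbf e$. The corresponding number becomes $\infty$. So only the following two cases need to be excluded, for every dynamics that satisfies our assumptions.

{\it Case 1: $\chi,\hat\chi\in(0,\infty)$.} Apply Lemma \ref{lem:geo}(a) for all rational $\xi$, together with the Borel--Cantelli lemma. The corresponding lower limits are then at least $\chi/2$ and $\hat\chi/2$. Thus, for some rational $\kappa$, the event in Theorem \ref{rate} occurs for all large $N$. By Fatou's lemma, this has probability zero.

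{\it Case 2: $\chi=\infty$ or $\hat\chi=\infty$.} Apply Lemma \ref{lem:geo}(b) for all integers $\xi\ge2$, with $\delta=1/3$. By the Borel--Cantelli lemma, both numbers are infinite.

For $i\ge1$, put $w=4^i$, $m=K_2i$ and $L=4wm$, where $K_2$ is a large integer. We use the profiles of slope $w$. Apply Lemma \ref{lem:geo}(a) with $\xi=8w$, and then Lemmas \ref{lem:exit} and \ref{lem:dyn}(a). Except with probability $Cw^3m^3e^{-cm}$, at all times in $[0,1]$, every such bigeodesic satisfies
\[
X_\gamma(m)\ge4wm,\qquad X_\pi(m)\le3wm\quad\text{for all }\pi=\pi_m^w(-x),\ 1\le x\le w,
\]
and the same holds with hats. These probabilities are summable in $i$ when $K_2$ is large. So the inequalities hold a.s.\ for all large $i$.

By (P1), $\pi_m^w(-x)$ then meets $\gamma$ at a vertex $z$ in the box. Compare the bigeodesic with the path from $z$ to $(0,1)$ that enters row $1$ at column $-x$. Using \eqref{cross}, and then the reflected argument, we obtain for $1\le x\le w$
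\[
S(x):=H_m^w(-x)+\sum_{l=1}^x\omega_{(-l,1)}\le0,\qquad\hat S(x):=\hat H_m^w(-x)+\sum_{l=1}^x\omega_{(l,0)}\le0.
\]
The four terms depend on disjoint sets of variables. Hence, at a fixed time, $S$ and $\hat S$ are independent random walks with mean step $-w^{-1/2}$. Put
\[
f_i=1\wedge\Big(1-\max_{1\le x\le w}\big(S(x)\vee\hat S(x)\big)\Big)^+.
\]
Lemma \ref{lem:rw1} gives $\P(f_i>0)\le C4^{-i}$. A path has at most $CL$ vertices in the box, so $|\nabla f_i|^2\le Ci\,4^i\,\1_{\{f_i>0\}}$ almost surely. Lemma \ref{lem:dyn}(b) therefore applies with $\theta=1/4$ and $\sigma_i=i$.

Fix $i_0$. Since $\sum_{i\ge i_0}1/i=\infty$, that lemma shows that a.s.\ there is no $t\in[0,1]$ with $f_i(\omega^t)=1$ for all $i\ge i_0$. A bigeodesic in Case 2 would provide such a time for some $i_0$. This excludes Case 2 and proves the theorem.
\end{proof}

\section{Examples}

Let $\mathscr A$ be either the set of single vertices of $\Z^2$ or the set of pairs of neighbors. Give each $A\in\mathscr A$ an independent Poisson clock of rate one. When this clock rings, update $\{\omega_v,v\in A\}$ with a Markov kernel $P_A$ that is reversible for the product exponential law on $A$. Start from $\omega^0=\omega$. The usual graphical construction defines a stationary reversible process. The next proof uses the forward--backward decomposition of Lyons and Zheng \cite{LZ}.

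\begin{lemma}\label{lem:rev}
This process satisfies Assumptions \ref{a1} and \ref{a2}.
\end{lemma}

\begin{proof}
Assumption \ref{a1} is clear. By stationarity, it suffices to verify Assumption \ref{a2} for $s=0$. Let $g$ be a bounded function of finitely many weights, and put $\mathcal Lg=\sum_A(P_Ag-g)$. The process
\[
M_t=g(\omega^t)-g(\omega^0)-\int_0^t\mathcal Lg(\omega^s)\,ds
\]
is a martingale. If $\omega^A$ denotes the result of one update of $\omega$ at $A$, then
\[
\E M_1^2=\sum_A\E\big(g(\omega^A)-g(\omega)\big)^2\le4\sum_A\E\,\Var_A\,g\le16\sum_v\E\,\Var_v\,g.
\]
Here $\Var_A$ is the variance with respect to the weights in $A$, and the last step is the Efron--Stein inequality. Let $\tilde M$ be the corresponding martingale for the process reversed at time $1$. It has the same law as $M$. For each $t\in[0,1]$, almost surely,
\[
2\big(g(\omega^t)-g(\omega^0)\big)=M_t-\tilde M_1+\tilde M_{1-t}.
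\]
Doob's inequality and right-continuity give Assumption \ref{a2}.
\end{proof}

\subsection{Independent resampling}

Let $\mathscr A$ consist of single vertices, and let $P_A$ replace the weight by an independent exponential variable. This is the dynamical exponential last passage percolation of \cite{B1}.

\begin{theorem}
Almost surely, dynamical exponential last passage percolation has no non-trivial bigeodesic at any time. It also satisfies the bound of Theorem \ref{rate}.
\end{theorem}

\begin{proof}
The kernel is reversible, so Lemma \ref{lem:rev} and Theorems \ref{main} and \ref{rate} apply.
\end{proof}

\subsection{Conservative dynamics}

Let $\mathscr A$ consist of pairs of neighbors. In the stirring dynamics, the two weights are exchanged. In the dynamics of Kipnis, Marchioro and Presutti \cite{KMP}, their sum is split between the two vertices in a uniformly distributed proportion.

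\begin{theorem}
The conclusions of Theorems \ref{main} and \ref{rate} hold for the stirring dynamics and for the Kipnis--Marchioro--Presutti dynamics.
\end{theorem}

\begin{proof}
An exchange is a measure-preserving involution. The second update samples two independent exponential variables conditionally on their sum. Both kernels are therefore reversible, and Lemma \ref{lem:rev} applies.
\end{proof}

\end{document}
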